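\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}

\title{\bf A Rayleigh inequality for clamped plates under tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^n$ be an open set of finite measure, $\Omega^*$ a ball of the same measure and $R_\Omega$ its radius. For $\tau>0$, let $\Lambda_1(\Omega,\tau)$ be the lowest eigenvalue of $\Delta^2-\tau\Delta$ with clamped boundary conditions. We prove that $\Lambda_1(\Omega,\tau)\ge\Lambda_1(\Omega^*,\tau)$ for every $\tau>0$ if $n=2$ or $n=3$, with equality only for balls. This settles the analogue of Rayleigh's conjecture for plates under tension in these dimensions. For $n\ge4$ we obtain the same inequality as soon as $\tau R_\Omega^2\ge10n^2$. We also show that the ball maximizes the mean deflection under a uniform load, in every dimension and for every tension. The proofs start from the flux-preserving rearrangement that Hamel, Nadirashvili and Russ introduced for operators with drift.
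\end{abstract}

\section{Introduction and main results}

In what follows $n\ge2$, $|A|$ is the Lebesgue measure of a set $A\subset\R^n$, $B_r$ is the open ball of radius $r$ centered at the origin, and $\alpha_n=|B_1|$. We write $\cO$ for the class of nonempty open subsets of $\R^n$ of finite measure. For $\Omega\in\cO$ we put $R_\Omega=(|\Omega|/\alpha_n)^{1/n}$ and $\Omega^*=B_{R_\Omega}$. Functions in $H^2_0(\Omega)$ are real-valued and are extended by zero to $\R^n$. Finally, $\nu=n/2-1$, $J_\nu$ and $I_\nu$ are the usual Bessel functions, $j_{\nu,k}$ is the $k$-th positive zero of $J_\nu$, and $j=j_{\nu,1}$, $\bar\jmath=j_{\nu+1,1}$.

The vibrations of a clamped plate subject to a uniform lateral tension $\tau$ are governed by
\[
\Delta^2u-\tau\Delta u=\Lambda u\ \text{ in }\Omega,\qquad u=|\nabla u|=0\ \text{ on }\partial\Omega .
\]
The lowest eigenvalue is
\begin{equation}\label{rayleigh}
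\Lambda_1(\Omega,\tau)=\min_{u\in H^2_0(\Omega)\setminus\{0\}}\frac{\int_\Omega\big((\Delta u)^2+\tau|\nabla u|^2\big)}{\int_\Omega u^2}.
\end{equation}

For $\tau=0$, Rayleigh conjectured that the disk has the lowest fundamental tone among plates of given area. Szeg\H o \cite{Sz} proved this under the hypothesis that the first eigenfunction has one sign, a hypothesis which fails for some domains. Talenti \cite{T81} rearranged the positive and negative parts separately and arrived at a variational problem on two balls. The conjecture was then proved by Nadirashvili \cite{N} for $n=2$, and by Ashbaugh and Benguria \cite{AB} for $n=2$ and $n=3$. For $n\ge4$ the two-ball problem only gives non-sharp bounds \cite{AL}; see \cite{L} for a conditional result.

Much less is known when $\tau\ne0$. The dependence of the eigenvalue on $\tau$ is studied in \cite{KLV}. Ashbaugh, Benguria and Mahadevan \cite{ABM} showed that the disk remains optimal under a small compression, that is, for small negative $\tau$. For the \emph{free} plate under tension, Chasman \cite{C} proved that the ball maximizes the fundamental tone. For the clamped plate under tension, the optimality of the ball has, to our knowledge, not been established for any $\tau>0$ in any dimension. It is the subject of this paper.

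\begin{theo}\label{th1}
Let $\Omega\in\cO$ and $\tau>0$. Assume that $n\in\{2,3\}$, or that $n\ge4$ and $\tau R_\Omega^2\ge10n^2$. Then
\begin{equation}\label{main}
\Lambda_1(\Omega,\tau)\ge\Lambda_1(\Omega^*,\tau).
\end{equation}
If equality holds, there is a ball $B$ such that $\Omega\subset B$ and $|B\setminus\Omega|=0$, and $\Omega=B$ when $n\le3$.
\end{theo}

The quotient \eqref{rayleigh} interpolates between the plate and the membrane, but \eqref{main} does not follow from these two cases. Minimizing the two terms separately gives a bound which is not attained by the ball, because the two minimizers differ. Letting $\tau\to\infty$ and using the Faber--Krahn inequality gives \eqref{main} only for tensions above a threshold that depends on the shape of $\Omega$. In Theorem \ref{th1} there is no threshold for $n\le3$, and for $n\ge4$ the threshold depends only on $n$ and $|\Omega|$.

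The proof also identifies the right-hand side of \eqref{main}.

\begin{cor}\label{cor1}
Under the assumptions of Theorem \ref{th1}, one has $\Lambda_1(\Omega,\tau)\ge a^2(a^2+\tau)$, where $a$ is the unique solution in $(j/R_\Omega,\bar\jmath/R_\Omega)$ of
\begin{equation}\label{root}
a\,\frac{J_{\nu+1}(aR_\Omega)}{J_\nu(aR_\Omega)}+b\,\frac{I_{\nu+1}(bR_\Omega)}{I_\nu(bR_\Omega)}=0,\qquad b=\sqrt{a^2+\tau}.
\end{equation}
Equality holds for balls.
\end{cor}

\begin{rem}
If the minimum in \eqref{rayleigh} is attained by a nonnegative function, then \eqref{main} holds for all $n\ge2$ and all $\tau>0$. This extension of Szeg\H o's theorem is Case 1 in Section \ref{sec31}.
\end{rem}

For the static problem no restriction on $n$ or $\tau$ is needed. Let $u\in H^2_0(\Omega)$ solve $\Delta^2u-\tau\Delta u=1$. Its integral is
\begin{equation}\label{defT}
T(\Omega,\tau)=\max_{v\in H^2_0(\Omega)}\int_\Omega\big(2v-(\Delta v)^2-\tau|\nabla v|^2\big).
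\end{equation}

\begin{theo}\label{th2}
For all $n\ge2$, $\Omega\in\cO$ and $\tau>0$, one has $T(\Omega,\tau)\le T(\Omega^*,\tau)$. If equality holds, $\Omega$ is as in the last sentence of Theorem \ref{th1}.
\end{theo}

For $\tau=0$ this inequality is due to Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL}.

\medskip
\noindent{\bf Open problem.} We do not prove \eqref{main} when $n\ge4$ and $0\le\tau R_\Omega^2<10n^2$. This range contains Rayleigh's original conjecture in those dimensions. The constant $10$ is not optimal, but our method cannot reach $\tau=0$; see Remark \ref{limit}.

\medskip
Let us describe the method. To prove a Faber--Krahn inequality for $-\Delta+v\cdot\nabla$, Hamel, Nadirashvili and Russ \cite{HNR} (see also \cite{HNR2}) replace a function $u$ by the radial function whose Laplacian has the same integral as $\Delta u$ over corresponding superlevel sets. Denote by $U(s)$ the decreasing rearrangement of $u^+$, and by $F(s)$ the integral of $-\Delta u$ over the superlevel set of measure $s$. Their radial function has slope $-c_*F$ in the variable $s$, where
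\begin{equation}\label{cstar}
c_*(s)=|\partial B_r|^{-2}=\big(n\alpha_n^{1/n}s^{1-1/n}\big)^{-2},\qquad s=|B_r|,
\end{equation}
and $|\partial B_r|$ is the area of the sphere. Their key estimate \cite[Proposition 3.5]{HNR}, a form of Talenti's inequality \cite{T76}, says that
\begin{equation}\label{key}
-U'=cF\quad\text{with}\quad0\le c\le c_* .
\end{equation}
This rearrangement is well adapted to plates. It does not increase $\int(\Delta u)^2$, it does not decrease $\int u^2$, and it keeps the flux through the nodal set. However, it \emph{increases} $\int|\nabla u|^2$, which is the wrong direction when $\tau>0$.

We therefore do not use the radial function as a competitor in \eqref{rayleigh}. We keep $c$ in \eqref{key} as an unknown coefficient and look for its worst value, much as the drift is treated in \cite{HNR}. For each $c$ the energy splits into two forms of second order, whose boundary behavior is given by two Riccati equations. On the larger of the sets $\{u>0\}$ and $\{u<0\}$, the worst coefficient is $c_*$ whenever the energy there can be negative. On the smaller one it need not be, so we do not obtain the usual two-ball problem. We obtain a more demanding inequality between Bessel functions. For $n\le3$ we deduce it from the tension-free inequality of \cite{AB} by a monotonicity argument.

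\medskip
\noindent{\bf Outline of the paper.} Section \ref{sec2} deals with the one-dimensional problem. The rearrangement and the proofs of Theorems \ref{th1} and \ref{th2} are in Section \ref{sec3}. The inequality between Bessel functions is proved in the Appendix.

\section{Comparison results on a fixed interval}\label{sec2}

\subsection{The case of a ball}

Let $\cJ(r)=\Gamma(\nu+1)(2/r)^\nu J_\nu(r)$ and $\cI(r)=\Gamma(\nu+1)(2/r)^\nu I_\nu(r)$, and let $\gamma\ge1$. Then $\cJ(|x|)$ and $\cI(\gamma|x|)$ solve $\Delta w=-w$ and $\Delta w=\gamma^2w$ respectively, and equal $1$ at the origin. Their logarithmic derivatives have the classical expansions \cite{W}
\begin{equation}\label{ML}
\begin{aligned}
X(r)&:=-\frac{\cJ'(r)}{\cJ(r)}=\frac{J_{\nu+1}(r)}{J_\nu(r)}=\sum_{k\ge1}\frac{2r}{j_{\nu,k}^2-r^2},\\
Y(r)=Y_\gamma(r)&:=\gamma\frac{\cI'(\gamma r)}{\cI(\gamma r)}=\gamma\frac{I_{\nu+1}(\gamma r)}{I_\nu(\gamma r)}=\sum_{k\ge1}\frac{2\gamma^2r}{j_{\nu,k}^2+\gamma^2r^2},
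\end{aligned}
\end{equation}
and they satisfy
\begin{equation}\label{ric}
X'=1+X^2-\frac{n-1}rX,\qquad Y'=\gamma^2-Y^2-\frac{n-1}rY .
\end{equation}
Thus $X(r)/r$ is positive and increasing on $(0,j)$, and $X$ increases from $-\infty$ to $0$ on $(j,\bar\jmath)$. Moreover $\partial_\gamma Y>0$, and $Y(r)/r$ is decreasing, with $rY'<Y$. We also have $Y'>0$: indeed $Y'(0)>0$, and at a first zero of $Y'$ we would have $Y''=(n-1)Y/r^2>0$, which is impossible.

It follows that $X+Y_\gamma$ has a unique zero $R=R(\gamma)$ in $(j,\bar\jmath)$, that it is negative on $(j,R)$, and that $R$ is a smooth decreasing function of $\gamma$. The function
\[
u_\gamma(x)=\frac{\cI(\gamma|x|)}{\cI(\gamma R)}-\frac{\cJ(|x|)}{\cJ(R)}
\]
belongs to $H^2_0(B_R)$ and solves $(\Delta+1)(\Delta-\gamma^2)u_\gamma=0$. Hence
\begin{equation}\label{ballupper}
\Lambda_1(B_R,\gamma^2-1)\le\gamma^2 .
\end{equation}

We now take the volume $s=|B_r|$ as variable, and set
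\[
S_1=|B_j|,\qquad S=S(\gamma)=|B_{R(\gamma)}|,
\]
\[
g_*(s)=|\partial B_r|\,\big(X(r)+Y_\gamma(r)\big),\qquad d(s)=d_\gamma(s)=X(r)^2-Y_\gamma(r)^2 .
\]
By \eqref{ric},
\begin{equation}\label{gstar}
g_*'=1+\gamma^2+d\ \text{ on }(0,S]\setminus\{S_1\},\qquad g_*(0)=g_*(S)=0 .
\end{equation}
On $(S_1,S)$ we have $g_*<0$ and $d>0$. The assumptions of Theorem \ref{th1} will be used only through the next statement, which is proved in the Appendix.

\begin{pro}\label{bessel}
Let $\gamma>1$. Assume that $n\in\{2,3\}$, or that $n\ge4$ and $(\gamma^2-1)R^2\ge10n^2$. Then $S<2S_1$ and
\begin{equation}\label{cond}
\int_0^td^+(s)\,ds<\int_{S-t}^Sd(s)\,ds\qquad\text{for all }t\in(0,S-S_1).
\end{equation}
\end{pro}

\subsection{Comparison of the Riccati equations}

Fix $V\in(0,S]$ and a measurable function $c$ on $(0,V)$ with $0\le c\le c_*$. Since $sc_*(s)$ is integrable near $0$, the Volterra equations associated with
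\[
p''=-cp,\qquad m''=\gamma^2cm,\qquad p(0)=m(0)=0,\quad p'(0)=m'(0)=1
\]
have unique solutions in $C^1([0,V])$, with absolutely continuous derivatives. Both $m$ and $m'$ are positive on $(0,V]$. Wherever $p'\neq0$, we put
\[
\Phi=\frac p{p'},\qquad\Psi=\gamma^2\frac m{m'},\qquad g=\Phi+\Psi ,
\]
so that $\Phi'=1+c\Phi^2$ and $\Psi'=\gamma^2-c\Psi^2$. The function $\Psi$ is defined and positive on all of $(0,V]$.

A star will indicate the choice $c=c_*$. With $s=|B_r|$ one finds
\[
p_*(s)=-|\partial B_r|\,\cJ'(r),\quad p_*'(s)=\cJ(r),\quad\Phi_*(s)=|\partial B_r|\,X(r),\quad\Psi_*(s)=|\partial B_r|\,Y(r).
\]
This agrees with the definition of $g_*$ above, and $d=c_*(\Phi_*^2-\Psi_*^2)$. Since $R<\bar\jmath$, we have $p_*>0$ on $(0,S]$. Also $p_*'>0$ on $[0,S_1)$ and $p_*'<0$ on $(S_1,S]$.

\begin{lem}\label{comp}
The function $p$ is positive on $(0,V]$, and the following hold.
\begin{itemize}
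\item[(a)] If $V<S_1$, then $p'(V)>0$ and
\[
0<g(V)\le H(V),\qquad\text{where }H(t):=(1+\gamma^2)t+\int_0^td^+(s)\,ds .
\]
\item[(b)] If $p'(V)<0$, then $V>S_1$ and $g(V)\le g_*(V)\le0$. Moreover $g(V)=0$ only if $V=S$ and $c=c_*$ almost everywhere.
\end{itemize}
\end{lem}

\begin{proof}
The equations give
\begin{equation}\label{wronski}
(p'p_*-pp_*')(s)=\int_0^s(c_*-c)pp_*,\qquad(m'm_*-mm_*')(s)=-\gamma^2\int_0^s(c_*-c)mm_* .
\end{equation}
By the first identity, $p/p_*$ is nondecreasing as long as $p>0$. Hence $p\ge p_*>0$ and $p'/p\ge p_*'/p_*$ on $(0,V]$. By the second one, $\Psi\ge\Psi_*$.

(a) If $V<S_1$, then $p'>0$ and $0<\Phi\le\Phi_*$ on $(0,V]$. Therefore
\[
g'=1+\gamma^2+c(\Phi^2-\Psi^2)\le1+\gamma^2+c_*(\Phi_*^2-\Psi_*^2)^+=H',
\]
and we integrate from $0$.

(b) The function $p$ is concave, so $\{p'<0\}=(s_0,V]$ for some $s_0>0$ with $p'(s_0)=0$. On this interval $p_*'<0$, whence $s_0\ge S_1$. Fix $s\in(s_0,V]$ and define on $[0,s]$ the functions
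\[
\varphi=-\frac{p}{p'(s)},\qquad\psi=\frac{\gamma^2m}{m'(s)},
\]
and likewise $\varphi_*$ and $\psi_*$. All four are positive on $(0,s]$, and \eqref{wronski} yields
\begin{equation}\label{diffg}
g_*(s)-g(s)=\int_0^s(c_*-c)(\varphi\varphi_*-\psi\psi_*).
\end{equation}
The function $\varphi_*-\psi_*$ is strictly concave, vanishes at $0$, and equals $-g_*(s)\ge0$ at $s$. So
\begin{equation}\label{order}
\varphi_*>\psi_*\quad\text{on }(0,s).
\end{equation}
Similarly, $\varphi-\psi$ is concave and equals $-g(s)$ at $s$, so $\varphi\ge\psi$ on $(0,s)$ if $g(s)\le0$. By \eqref{diffg}, the inequality $g(s)\le0$ thus implies $g(s)\le g_*(s)$, with equality only if $c=c_*$ almost everywhere on $(0,s)$.

Now $g$ is continuous on $(s_0,V]$ and tends to $-\infty$ at $s_0$. It cannot vanish at a point $s\in(s_0,V)$, since this would give $0\le g_*(s)<0$. Hence $g(V)\le0$, and the implication above applies at $s=V$. Finally, $g_*(V)=0$ only if $V=S$.
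\end{proof}

\subsection{A splitting of the energy}

We call $(c,F,U)$ an \emph{admissible triple} on $(0,V)$ if $c$ is measurable with $0\le c\le c_*$, if $F\in H^1(0,V)$ is nonnegative with $F(0)=0$, and if $U(s)=\int_s^VcF$ belongs to $L^2(0,V)$ and is not identically zero. We then put $W(s)=\int_0^sU$, so that $W(V)>0$.

Every $G\in H^1(0,V)$ with $G(0)=0$ satisfies $G(s)^2=o(s)$ as $s\to0$. In particular $c_*G^2$ is integrable. Since $U$ is nonincreasing and square integrable, $sU(s)^2\to0$. So $FU$ and $WU$ tend to $0$ at the origin, and integration by parts gives
\begin{equation}\label{ibp}
\int_0^VF'U=\int_0^VcF^2,\qquad\int_0^VcFW=\int_0^VU^2 .
\end{equation}
The energy of the triple is
\[
\cQ=\int_0^V\big(F'^2+(\gamma^2-1)cF^2-\gamma^2U^2\big).
\]

\begin{lem}\label{split}
Let $V\le S$ and let $(c,F,U)$ be admissible on $(0,V)$. Put
\[
P=F+\gamma^2W,\qquad M=F-W,\qquad\xi=P(V),\qquad\eta=\gamma^2M(V).
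\]
Then $(\xi,\eta)\ne(0,0)$, $\xi+\eta=(1+\gamma^2)F(V)$, and
\begin{equation}\label{lower}
(1+\gamma^2)\,\cQ\ge\frac{p'(V)}{p(V)}\,\xi^2+\frac{\eta^2}{\Psi(V)},
\end{equation}
with equality only if $P$ is a multiple of $p$ and $M$ is a multiple of $m$. If $p'(V)>0$, or if $p'(V)<0$ and $g(V)<0$, then
\begin{equation}\label{lower2}
\cQ\ge(1+\gamma^2)\,\frac{F(V)^2}{g(V)} .
\end{equation}
\end{lem}

\begin{proof}
The first two assertions follow from $P-M=(1+\gamma^2)W$ and $P+\gamma^2M=(1+\gamma^2)F$. By \eqref{ibp},
\begin{align*}
\int_0^V(P'^2-cP^2)&=\int_0^V\big(F'^2+(2\gamma^2-1)cF^2+(\gamma^4-2\gamma^2)U^2-\gamma^4cW^2\big),\\
\int_0^V(M'^2+\gamma^2cM^2)&=\int_0^V\big(F'^2+(\gamma^2-2)cF^2+(1-2\gamma^2)U^2+\gamma^2cW^2\big).
\end{align*}
Adding $\gamma^2$ times the second line to the first, we get
\[
(1+\gamma^2)\,\cQ=\int_0^V(P'^2-cP^2)+\gamma^2\int_0^V(M'^2+\gamma^2cM^2).
\]
Since $p$ and $m$ are positive on $(0,V]$, Picone's identity gives
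\begin{align*}
\int_0^V(P'^2-cP^2)&=\frac{p'(V)}{p(V)}P(V)^2+\int_0^Vp^2\big((P/p)'\big)^2,\\
\int_0^V(M'^2+\gamma^2cM^2)&=\frac{m'(V)}{m(V)}M(V)^2+\int_0^Vm^2\big((M/m)'\big)^2 .
\end{align*}
There is no contribution from the origin, because $P^2$ and $M^2$ are $o(s)$ while $p'/p$ and $m'/m$ are $O(1/s)$. This proves \eqref{lower} and the statement on equality.

Finally, with $\Phi,\Psi,g$ evaluated at $V$,
\[
\frac{\xi^2}\Phi+\frac{\eta^2}\Psi=\frac{(\xi+\eta)^2}g+\frac{(\Psi\xi-\Phi\eta)^2}{\Phi\Psi g}.
\]
In both cases listed in the lemma $\Phi\Psi g>0$, and \eqref{lower2} follows.
\end{proof}

\section{Proof of the main inequalities}\label{sec3}

\subsection{Proof of the inequality $\Lambda_1(\Omega,\tau)\ge\Lambda_1(\Omega^*,\tau)$}\label{sec31}

We first establish \eqref{key} for an arbitrary function in $H^2_0(\Omega)$. We use repeatedly that $\Delta u=0$ almost everywhere on each level set of such a function. The derivative $F'$ below is a pseudo-rearrangement of $-\Delta u$ in the sense of Alvino and Trombetti \cite{AT}.

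\begin{pro}\label{rearr}
Let $\Omega\in\cO$ and $u\in H^2_0(\Omega)$, with $V=|\{u>0\}|>0$. Let $U$ be the decreasing rearrangement of $u^+$ on $(0,V)$. Then there are $c$ and $F$ such that $(c,F,U)$ is admissible on $(0,V)$ and
\[
F(V)=-\int_{\{u>0\}}\Delta u,\qquad\int_0^VF'^2\le\int_{\{u>0\}}(\Delta u)^2,\qquad\int_0^VcF^2=\int_{\{u>0\}}|\nabla u|^2 .
\]
\end{pro}

\begin{proof}
By Ryff's theorem \cite{Ry}, there is a measure-preserving map $\sigma:\{u>0\}\to(0,V)$ such that $u=U\circ\sigma$ almost everywhere. Define
\[
F(s)=-\int_{\{\sigma<s\}}\Delta u .
\]
The linear form $w\mapsto-\int_{\{u>0\}}(w\circ\sigma)\Delta u$ on $L^2(0,V)$ has norm at most $\|\Delta u\|_{L^2(\{u>0\})}$. Taking indicator functions of intervals, we see that $F\in H^1(0,V)$ and that $F'$ represents this form. This gives the bound on $\int F'^2$. The choice $w=U$ gives
\begin{equation}\label{dirichlet}
\int_0^VF'U=-\int u^+\Delta u=\int_{\{u>0\}}|\nabla u|^2 .
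\end{equation}

For $t\ge0$ let $h(t)=-\int_{\{u>t\}}\Delta u=F(|\{u>t\}|)$. Since $\Delta u$ vanishes almost everywhere on level sets, $h$ is continuous and $F=h\circ U$ on $(0,V]$, where we set $U(V)=0$. For $0\le t_2<t_1$, we multiply $-\Delta u$ by $\min\{(u-t_2)^+,t_1-t_2\}$ and integrate:
\[
\int_{\{t_2<u<t_1\}}|\nabla u|^2=\int_{t_2}^{t_1}h(t)\,dt .
\]
Hence $h\ge0$ and $F\ge0$.

Let $0<s_1<s_2\le V$ and $t_i=U(s_i)$, and assume that $t_1>t_2$. For $t\in(t_2,t_1)$ we have $s_1\le|\{u>t\}|\le s_2$, and the set $\{t_2<u<t_1\}$ has measure at most $s_2-s_1$. The co-area formula, the isoperimetric inequality and the Cauchy--Schwarz inequality give
\[
\frac{(t_1-t_2)^2}{c_*(s_1)}\le\Big(\int_{\{t_2<u<t_1\}}|\nabla u|\Big)^2\le(s_2-s_1)(t_1-t_2)\max_{[s_1,s_2]}F .
\]
Therefore, whether or not $t_1>t_2$,
\[
0\le U(s_1)-U(s_2)\le(s_2-s_1)\,c_*(s_1)\max_{[s_1,s_2]}F .
\]
So $U$ is locally Lipschitz on $(0,V]$, and $0\le-U'\le c_*F$ almost everywhere. Put $c=-U'/F$ where $F>0$, and $c=0$ elsewhere. The triple $(c,F,U)$ is admissible, and the last identity of the proposition follows from \eqref{ibp} and \eqref{dirichlet}.
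\end{proof}

Let now $\Omega$ and $\tau$ be as in Theorem \ref{th1}. By \eqref{ML}, the left-hand side of \eqref{root} is increasing in $a$ on $(j/R_\Omega,\bar\jmath/R_\Omega)$, and it goes from $-\infty$ to a positive value. So the root $a$ exists and is unique. With $\gamma=b/a>1$, equation \eqref{root} means that $aR_\Omega=R(\gamma)$. Since $\Lambda_1(a\Omega,a^{-2}\tau)=a^{-4}\Lambda_1(\Omega,\tau)$, we may replace $\Omega$ by $a\Omega$ and assume that
\[
|\Omega|=S,\qquad\tau=\gamma^2-1 .
\]
The quantity $\tau R_\Omega^2$ is unchanged, so Proposition \ref{bessel} applies. We shall show that
\begin{equation}\label{goal}
Q(u):=\int_\Omega\big((\Delta u)^2+(\gamma^2-1)|\nabla u|^2-\gamma^2u^2\big)\ge0\quad\text{for all }u\in H^2_0(\Omega).
\end{equation}

Let $u\ne0$ and $V_\pm=|\{\pm u>0\}|$. Changing the sign of $u$ if necessary, we assume that $V_+\ge V_-$. Apply Proposition \ref{rearr} to $u$, and also to $-u$ if $V_->0$. The resulting objects carry the subscripts $+$ and $-$. With the convention $\cQ_-=0$ if $V_-=0$, we have
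\[
Q(u)\ge\cQ_++\cQ_-,\qquad V_++V_-\le S .
\]
Since $\int\Delta u=0$ and $\Delta u=0$ almost everywhere on $\{u=0\}$, the two fluxes coincide, as in \cite{T81}:
\[
\ell:=F_+(V_+)=\int_{\{u<0\}}\Delta u,\qquad\text{and }\ell=F_-(V_-)\text{ if }V_->0 .
\]

\medskip
\noindent\emph{Case 1: $V_-=0$.} Then $\ell=0$. In Lemma \ref{split}, applied to the triple of $u$, we have $\eta=-\xi\ne0$. If $p_+'(V_+)\ge0$, then \eqref{lower} shows that $\cQ_+>0$. If $p_+'(V_+)<0$, then \eqref{lower} and Lemma \ref{comp}(b) give
\begin{equation}\label{case1}
(1+\gamma^2)\,\cQ_+\ge\xi^2\,\frac{g_+(V_+)}{\Phi_+(V_+)\Psi_+(V_+)}\ge0,
\end{equation}
because $g_+(V_+)\le0$ and $\Phi_+(V_+)<0$. Proposition \ref{bessel} is not used in this case.

\medskip
\noindent\emph{Case 2: $V_->0$.} We claim that $Q(u)>0$. Since $V_-\le S/2<S_1$, Lemma \ref{comp}(a), \eqref{lower} and \eqref{lower2} give
\begin{equation}\label{minus}
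\cQ_->0\qquad\text{and}\qquad\cQ_-\ge(1+\gamma^2)\frac{\ell^2}{H(V_-)} .
\end{equation}
If $p_+'(V_+)\ge0$, then $\cQ_+\ge0$ by \eqref{lower}, and the claim follows.

Assume that $p_+'(V_+)<0$. By Lemma \ref{comp}(b), the number $t=S-V_+$ lies in $[V_-,S-S_1)$. Using \eqref{cond}, \eqref{gstar} and Lemma \ref{comp}(b) in turn, we get
\[
H(V_-)\le H(t)<(1+\gamma^2)t+\int_{S-t}^Sd=-g_*(V_+)\le-g_+(V_+).
\]
In particular $g_+(V_+)<0$, and \eqref{lower2} gives $\cQ_+\ge-(1+\gamma^2)\ell^2/|g_+(V_+)|$. If $\ell\ne0$, the second inequality in \eqref{minus} shows that $\cQ_++\cQ_->0$. If $\ell=0$, the first one does. The claim is proved.

\medskip
Thus \eqref{goal} holds, that is, $\Lambda_1(\Omega,\gamma^2-1)\ge\gamma^2$. This applies in particular to $B_R$, and with \eqref{ballupper} it gives $\Lambda_1(B_R,\gamma^2-1)=\gamma^2$. Scaling back, we obtain \eqref{main} and Corollary \ref{cor1}.\qed

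\subsection{The case of equality in \eqref{main}}

We use the theorem of Brothers and Ziemer \cite{BZ} (see also \cite{BF}) in the following form. Let $u\in H^1(\R^n)$ be nonnegative with $|\{u>0\}|<\infty$, and let $u^*$ be its Schwarz symmetrization. If $\int|\nabla u|^2=\int|\nabla u^*|^2$ and $\nabla u^*\ne0$ almost everywhere on $\{u^*>0\}$, then $u$ is a translate of $u^*$.

\begin{lem}\label{rigid}
In Proposition \ref{rearr}, assume that $V=|\Omega|$, that $c=c_*$ almost everywhere, and that $F>0$ on $(0,V)$. Then $\Omega\subset B$ and $|B\setminus\Omega|=0$ for some ball $B$, and $\Omega=B$ if $n\le3$.
\end{lem}

\begin{proof}
We have $u\ge0$, $u^*(x)=U(\alpha_n|x|^n)$ and $U'=-c_*F<0$. Moreover
\[
\int|\nabla u|^2=\int_0^Vc_*F^2=\int_0^V\frac{U'^2}{c_*}=\int|\nabla u^*|^2 .
\]
So $u$ is a translate of $u^*$, which is positive exactly on a ball of measure $|\Omega|$. Call $B$ the translated ball. As $u=0$ almost everywhere outside $\Omega$, the sets $B\setminus\Omega$ and $\Omega\setminus B$ are negligible. Since $\Omega$ is open, $\Omega\subset B$. If $n\le3$, then $u$ is continuous and vanishes at every point outside $\Omega$, whence $B\subset\Omega$.
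\end{proof}

Assume now that equality holds in \eqref{main}. We keep the normalization of Section \ref{sec31} and let $u$ be a minimizer in \eqref{rayleigh}, so that $Q(u)=0$. Then we are in Case 1, with $p_+'(V_+)<0$, and both inequalities in \eqref{case1} are equalities.

By Lemma \ref{comp}(b), $V_+=S$ and $c_+=c_*$ almost everywhere. By Lemma \ref{split}, $P$ and $M$ are multiples of $p_*$ and $m_*$. Let $\varphi_*$ and $\psi_*$ be the functions from the proof of Lemma \ref{comp}, with $s=S$. They take the same value at $S$, because $g_*(S)=0$. Since $P(S)=\xi=\gamma^2W(S)>0$ and $\gamma^2M(S)=-\xi$, we find
\[
(1+\gamma^2)F_+=P+\gamma^2M=\frac{\xi}{\varphi_*(S)}(\varphi_*-\psi_*).
\]
This is positive on $(0,S)$ by \eqref{order}. Lemma \ref{rigid} completes the proof of Theorem \ref{th1}.\qed

\subsection{Proof of Theorem \ref{th2}}

In this subsection $S=|\Omega|$, and $\tau>0$ is arbitrary. For $0\le c\le c_*$ and $G\in H^1_0(0,S)$, put
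\[
\cT_c(G)=\int_0^S\big(c\,(2sG-\tau G^2)-G'^2\big)\,ds .
\]
Given $G$, let $v\in H^2(\Omega^*)\cap H^1_0(\Omega^*)$ solve $-\Delta v=G'(\alpha_n|x|^n)$. This function is radial, and the divergence theorem gives $v(x)=\int_{\alpha_n|x|^n}^Sc_*G$. Its gradient vanishes on $\partial\Omega^*$, because $G(S)=0$. So $v\in H^2_0(\Omega^*)$, and using it in \eqref{defT} gives
\begin{equation}\label{Tball}
\cT_{c_*}(G)\le T(\Omega^*,\tau)\qquad\text{for all }G\in H^1_0(0,S).
\end{equation}

Let $u$ be the maximizer in \eqref{defT} for $\Omega$. Since $\int u=T(\Omega,\tau)>0$, Proposition \ref{rearr} provides a triple $(c,F,U)$ on some interval $(0,V)$. We have $F(V)=\int_{\Omega\cap\{u\le0\}}\Delta u$, and therefore
\[
F(V)^2\le(S-V)\int_{\{u\le0\}}(\Delta u)^2 .
\]
Extend $c$ by $0$ on $(V,S)$, and extend $F$ as an affine function vanishing at $S$. Then $F\in H^1_0(0,S)$ and $\int_0^SF'^2\le\int(\Delta u)^2$. Also $\int u\le\int_0^VU=\int_0^S s\,cF\,ds$. Hence $T(\Omega,\tau)\le\cT_c(F)$.

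Let $G=\min\{F,s/\tau\}$. Since $F-G\in H^1_0(0,S)$ and $G'=1/\tau$ almost everywhere on $\{F>G\}$, we have $\int F'^2=\int G'^2+\int(F'-G')^2$. In addition,
\[
2sF-\tau F^2\le2sG-\tau G^2\qquad\text{and}\qquad2sG-\tau G^2\ge sG\ge0 .
\]
It follows that
\[
T(\Omega,\tau)\le\cT_c(F)\le\cT_c(G)\le\cT_{c_*}(G)\le T(\Omega^*,\tau).
\]

If all these quantities are equal, then $F=G$, and $F$ maximizes $\cT_{c_*}$ by \eqref{Tball}. Thus $-F''=c_*(s-\tau F)\ge0$. As $F$ is concave and not identically zero, it is positive on $(0,S)$. The equality $\cT_c(F)=\cT_{c_*}(F)$ then forces $c=c_*$ almost everywhere on $(0,S)$, and in particular $V=S$. We conclude with Lemma \ref{rigid}.\qed

\section{Appendix}

We write $Z=-X$. On $(j,R]$ the function $Z$ is positive and decreasing, and $Z\ge Y$ with equality only at $R$.

\subsection{Proof of Proposition \ref{bessel} for $n=2$ and $n=3$}

Our starting point is the inequality by which Ashbaugh and Benguria solve the two-ball problem.

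\begin{theo}[\cite{AB}]\label{thAB}
Let $n\in\{2,3\}$, let
\[
f(r)=r^{n-1}\Big(\frac{J_{\nu+1}(r)}{J_\nu(r)}+\frac{I_{\nu+1}(r)}{I_\nu(r)}\Big),
\]
and let $k$ be the first positive zero of $f$. Then $k^n<2j^n$, and $f(x)+f(y)\le0$ whenever $j<x<k$, $y>0$ and $x^n+y^n=k^n$.
\end{theo}

Here $k=R(1)$. By \eqref{gstar} with $\gamma=1$, the theorem says that $S(1)<2S_1$ and that
\begin{equation}\label{ABvol}
\int_0^td_1(s)\,ds\le\int_0^td_1(S(1)-s)\,ds\qquad\text{for }0<t<S(1)-S_1 .
\end{equation}
We now show that tension improves both sides of this inequality. The next lemma holds in every dimension.

\begin{lem}\label{mono}
Fix $s>0$. The function $\gamma\mapsto d_\gamma(S(\gamma)-s)$ is increasing on the interval of those $\gamma\ge1$ for which $S(\gamma)-s>S_1$.
\end{lem}

\begin{proof}
Primes denote derivatives with respect to $r$. We first check that the positive function $N=r^{n-1}\partial_\gamma Y$ is increasing in $r$. Differentiating $(r^{n-1}Y)'=r^{n-1}(\gamma^2-Y^2)$ with respect to $\gamma$ gives
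\[
N'=2\gamma r^{n-1}-2YN .
\]
This is positive for small $r$, since $YN=O(r^{n+1})$. At a first zero of $N'$ we would have $N=\gamma r^{n-1}/Y$, and hence
\[
N''=2\gamma r^{n-2}\big(n-1-rY'/Y\big)>0,
\]
which is impossible.

Let $D(r,\gamma)=Z^2-Y^2$ and $\Theta=-D'/(2YN)$ on $(j,R]$. By \eqref{ric},
\[
-\frac{D'}2=Z+Z^3+\frac{n-1}rZ^2+YY' .
\]
The form $Y=\gamma\,(\cI'/\cI)(\gamma r)$ gives $rY'=\gamma\,\partial_\gamma Y-Y$. Therefore
\[
\Theta(r)=\frac{Z+Z^3+\big((n-1)Z^2-Y^2\big)/r}{YN}+\frac\gamma{r^n}.
\]
On $(j,R]$ the functions $Z$ and $(n-1)Z^2-Y^2$ are nonnegative and decreasing, while $YN$ is positive and increasing. So $\Theta$ is positive and decreasing there.

Define $x=x(\gamma)\in(j,R)$ by $|B_x|=S(\gamma)-s$. Differentiating the identity $D(R(\gamma),\gamma)=0$, we get
\[
x^{n-1}\frac{dx}{d\gamma}=R^{n-1}\frac{dR}{d\gamma}=-\frac1{\Theta(R)} .
\]
Consequently
\[
\frac d{d\gamma}D(x(\gamma),\gamma)=2\,(Y\partial_\gamma Y)(x)\Big(\frac{\Theta(x)}{\Theta(R)}-1\Big)>0 .\qedhere
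\]
\end{proof}

Let $n\in\{2,3\}$ and $\gamma>1$. Then $S(\gamma)<S(1)<2S_1$. On $(0,j)$, \eqref{ML} shows that $X>Y_1$ and $Y_\gamma>Y_1$. Hence $d_\gamma^+<d_1$ on $(0,S_1)$. For $0<t<S(\gamma)-S_1$, inequality \eqref{ABvol} and Lemma \ref{mono} now give
\[
\int_0^td_\gamma^+(s)\,ds<\int_0^td_1(s)\,ds\le\int_0^td_1(S(1)-s)\,ds\le\int_0^td_\gamma(S(\gamma)-s)\,ds .
\]
This is \eqref{cond}.\qed

\subsection{Proof of Proposition \ref{bessel} for $n\ge4$}

We need three elementary bounds, the first of which is due to Amos \cite{Am}:
\begin{align}
(rY)^2+n\,rY&>\gamma^2r^2&&\text{for }r>0,\label{b1}\\
rZ&\le\frac1{\log(r/j)}&&\text{for }j<r\le R,\label{b2}\\
rX&\le\frac n{1-(r/j)^n}&&\text{for }0<r<j.\label{b3}
\end{align}
All three follow from \eqref{ric}.
\begin{itemize}
\item The function $w=rY$ satisfies $rw'=\gamma^2r^2-w^2-(n-2)w$, and $rw'<2w$ because $rY'<Y$. This gives \eqref{b1}.
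\item The function $w=rZ$ satisfies $rw'=-r^2-w^2-(n-2)w$, so $(1/w)'\ge1/r$. As $1/w$ vanishes at $j$, we get \eqref{b2}.
\item The function $w=rX$ satisfies $rw'\ge w^2-nw$, so $(r^{-n}/w)'\le-r^{-n-1}$. Integration from $r$ to $j$ gives \eqref{b3}.
\end{itemize}

By assumption $\gamma^2R^2>10n^2$. Since $2.7^2+2.7<10$, \eqref{b1} gives $RZ(R)=RY(R)>2.7\,n$. By \eqref{b2},
\[
S/S_1=(R/j)^n<e^{1/2.7}<1.45 .
\]
In particular $S<2S_1$ and $S-S_1<\frac9{29}S$.

Let $y=(9/29)^{1/n}R$, so that $|B_y|>S-S_1$ and $(y/j)^n<0.45$. By \eqref{b3}, $yX(y)<\frac{20}{11}n$. On the other hand, as $n\ge4$,
\[
\gamma^2y^2>10\Big(\frac9{29}\Big)^{1/2}n^2>5.5\,n^2>\Big(\Big(\frac{20}{11}\Big)^2+\frac{20}{11}\Big)n^2 ,
\]
and \eqref{b1} gives $yY(y)>\frac{20}{11}n$. Thus $X(y)<Y(y)$. Since $X(r)/r$ increases and $Y(r)/r$ decreases, $0<X<Y$ on $(0,y]$. So $d^+=0$ on $(0,S-S_1)$. The left-hand side of \eqref{cond} therefore vanishes, while its right-hand side is positive.\qed

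\begin{rem}\label{limit}
The proof of Theorem \ref{th1} works in any dimension for every $\gamma>1$ such that $S<2S_1$ and \eqref{cond} hold. For $n\ge4$ one has $R(1)^n>2j^n$ (see \cite{AB,AL}), so the first of these conditions fails for $\gamma$ close to $1$. Small tensions in high dimensions thus meet the same obstruction as Rayleigh's original conjecture.
\end{rem}

\end{document}
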